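\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diver}{div}
\newcommand{\RR}{\mathbb R}
\newcommand{\SU}{\mathsf{SU}}
\numberwithin{equation}{section}

\title[Families of non-K\"ahler shrinking Ricci solitons]{Continuous families of compact non-K\"ahler gradient shrinking Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We produce compact gradient shrinking Ricci solitons that are non-Einstein, nowhere locally K\"ahler and locally irreducible out of arbitrary positive Einstein manifolds. There is a product $P$ of five spheres such that, for every closed manifold $F$, the moduli space of positive Einstein metrics on $F$ injects into the moduli space of such solitons on $P\times F$. These solitons therefore occur in continuous families of arbitrarily large dimension, and every finite group is the fundamental group of one of them. The metrics are warped products over a sphere. They are perturbations of an explicit solution of the equations with infinite fibre dimension. The proof uses no computer assistance.
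\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Riemannian metric $G$ is a \emph{shrinking Ricci soliton} if
\begin{equation}\label{eq:soliton}
 \Ric_G+\tfrac12\mathcal L_ZG=\lambda G
\end{equation}
for a vector field $Z$ and a constant $\lambda>0$. Such metrics shrink self-similarly under Ricci flow and model its finite-time singularities. On a closed manifold, Perelman \cite[\S\S2--3]{Perelman} showed that $Z$ is the sum of a Killing field and a gradient. Thus
\begin{equation}\label{eq:gradient}
 \Ric_G+\Hess_Gf=\lambda G
\end{equation}
for a function $f$, the \emph{potential}, which is unique up to a constant.

For a long time, every known compact non-Einstein example was K\"ahler \cite{Koiso,Cao,WangZhu,DancerWang}, or was obtained from K\"ahler and Einstein examples by taking products and quotients. Call a compact shrinking soliton \emph{essential} if
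\begin{itemize}
\item it is not Einstein,
\item no nonempty open subset carries a parallel orthogonal complex structure, and
\item no nonempty open subset is a nontrivial Riemannian product.
\end{itemize}
Whether essential solitons exist is a question of Tian and Cao \cite[Question~9.1]{Derdzinski}. Buttsworth and Wood \cite{BW} recently answered it by a computer-assisted construction on an eight-dimensional Fano manifold. Their soliton has cohomogeneity one and is an isolated zero of their matching map.

This leaves open how large the class of essential solitons is. One may ask whether they can be deformed, and whether they share the topological features of Fano manifolds, which are simply-connected and have $b_2>0$. We show that the class contains a copy of every moduli space of positive Einstein metrics. All manifolds below are connected.

\begin{maintheorem}
For every $p\ge3$ there is an integer $q_*(p)\geq2$ with the following property. Let $(F_i,h_i)$, $0\le i\le p$, be closed Einstein manifolds with $\Ric_{h_i}=\frac p2h_i$ and dimensions $q_i\ge q_*(p)$. Then
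\[
 M=S^p\times F_0\times\dots\times F_p
\]
admits an essential gradient shrinking Ricci soliton
\[
 G=g+\sum_{i=0}^pe^{2u_i}h_i,\qquad \lambda=\frac p2 .
\]
The metric $g$, the functions $u_i$ and the potential are defined on $S^p$, and depend only on $(q_0,\dots,q_p)$.
\end{maintheorem}

No symmetry or nondegeneracy is required of the metrics $h_i$. The lower bound on their dimensions can be met by multiplying with round spheres, which gives the following transfer principle.

\begin{corollary}\label{cor:transfer}
Let $q=q_*(3)$ and $P=S^3\times(S^q)^4$. For every closed manifold $F$, there is an injective map
\[
 \left\{\begin{array}{c}\text{positive Einstein}\\ \text{metrics on }F\end{array}\right\}\Big/\text{homothety}
 \;\longrightarrow\;
 \left\{\begin{array}{c}\text{essential solitons}\\ \text{on }P\times F\end{array}\right\}\Big/\text{homothety}.
\]
It takes smooth families of metrics to smooth families of solitons.
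\end{corollary}

\begin{corollary}\label{cor:consequences}
Essential solitons have the following properties.
\begin{enumerate}[\rm(i)]
\item Given $d\geq1$, in every sufficiently large dimension some closed simply-connected manifold carries a smooth $d$-parameter family of pairwise non-homothetic essential solitons. The product of spheres $P\times S^5$ carries uncountably many.
\item A group is the fundamental group of an essential soliton if and only if it is finite.
\item Given $k\geq1$, in every sufficiently large dimension there is a $k$-connected essential soliton.
\item On $P\times S^5$ there is a sequence of essential solitons with fixed $\lambda$, bounded diameter and bounded entropy, whose sectional curvatures are unbounded.
\end{enumerate}
\end{corollary}

Deformations of compact solitons were studied by Podest\`a and Spiro \cite{PS} and by Kr\"oncke \cite{Kroencke}. The continuous families previously known to us are Einstein or K\"ahler, up to products and quotients. Warped products over an interval give many noncompact solitons, including the steady examples of Ivey \cite{Ivey} and the shrinking examples of Angenent and Knopf \cite{AK}. In the compact doubly warped setting, the numerical searches of Dancer, Hall and Wang \cite{DHW} found only Einstein metrics. Our base has dimension at least three, and we use one warping function for each of its coordinate functions.

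The construction is as follows. In terms of $v_i=\sqrt{q_i}\,u_i$, the soliton equation is a system on the base that depends analytically on $\varepsilon_i=q_i^{-1/2}$. At $\varepsilon=0$ it says that the components of $v$ are eigenfunctions of a drift Laplacian with eigenvalue $2\lambda$, and that the Bakry--\'Emery Ricci tensor exceeds $\lambda g$ by the metric pulled back by $v$. A round sphere with its standard embedding solves this system when $p\ge3$. Writing $v$ as a radial graph removes the diffeomorphism freedom and determines the soliton vector field. The linearised problem then reduces to a quadratic equation for a Laplace eigenvalue, whose only positive root lies in a gap of the spectrum. The implicit function theorem completes the proof.

Several of the ingredients are familiar. The Bakry--\'Emery tensor appears as a limit of warped products in the work of Lott \cite{Lott}. The limiting system is a version, with a quadratic potential, of the soliton equation for the coupled flows of List \cite{List} and M\"uller \cite{Mueller}. The gauge is a variant of that of DeTurck \cite{DeTurck}. The role of the eigenvalue $2\lambda$ in the deformation theory of solitons is well known \cite{PS,Kroencke}.

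The method has two limitations. We do not compute $q_*(p)$, and we obtain no information in low dimensions, in particular none in dimension four.

\section{Geometric preliminaries}\label{sec:geometry}

We use the conventions $\Delta=\tr\nabla^2$ and $R(Y,Y')=[\nabla_Y,\nabla_{Y'}]-\nabla_{[Y,Y']}$. Functions and vector fields on a factor of a product are identified with their lifts.

\subsection{Curvature of multiply warped metrics}

Let $(B,g)$ be a closed manifold, and let $(F_i,h_i)$ be closed manifolds of dimension $q_i$ with $\Ric_{h_i}=\lambda h_i$. Given $u_i\in C^\infty(B)$, put
\begin{equation}\label{eq:warped}
 G=g+\sum_ie^{2u_i}h_i,\qquad U=\sum_iq_iu_i,\qquad A_i=\Hess_gu_i+du_i\otimes du_i .
\end{equation}
We also regard $A_i$ as an endomorphism of $TB$.

Let $Y,Y'$ be vector fields on $B$, let $V,W$ be vector fields on $F_i$, and let $V'$ be a vector field on $F_j$ with $j\ne i$. The Koszul formula gives
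\begin{gather*}
 \nabla_YY'=\nabla^g_YY',\qquad \nabla_YV=\nabla_VY=Y(u_i)V,\\
 \nabla_VW=\nabla^{h_i}_VW-G(V,W)\nabla u_i,\qquad \nabla_VV'=0 .
\end{gather*}
It follows that
\begin{equation}\label{eq:mixed}
 R(Y,V)Y'=A_i(Y,Y')V,\qquad R(Y,V)W=-G(V,W)A_iY,\qquad R(Y,V)V'=0 .
\end{equation}
By the Gauss equation, a plane tangent to $F_i$ has sectional curvature
\begin{equation}\label{eq:fibre-curvature}
 \sec_G=e^{-2u_i}\sec_{h_i}-|du_i|_g^2 .
\end{equation}
The Ricci tensor has no components between different factors, and
\begin{equation}\label{eq:ricci}
\begin{aligned}
 \Ric_G|_{TB}&=\Ric_g-\Hess_gU-\sum_iq_i\,du_i\otimes du_i,\\
 \Ric_G|_{TF_i}&=\bigl(\lambda e^{-2u_i}-\Delta_gu_i-\langle dU,du_i\rangle_g\bigr)\,e^{2u_i}h_i .
\end{aligned}
\end{equation}
These formulas follow by applying \cite[Proposition~9.106]{Besse} to one fibre at a time.

\subsection{The soliton equation on the base}

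For $v=(v_i)$, write $dv\otimes dv=\sum_idv_i\otimes dv_i$. Define the real analytic function
\[
 N(\varepsilon,s)=s\int_0^1e^{-2t\varepsilon s}\,dt,\qquad \varepsilon,s\in\RR .
\]
Then $N(0,s)=s$, and $N(\varepsilon,s)=(1-e^{-2\varepsilon s})/(2\varepsilon)$ for $\varepsilon\ne0$.

\begin{proposition}\label{prop:reduction}
Let $\varepsilon_i=q_i^{-1/2}$. Suppose that a metric $g$, functions $v_i$ and a vector field $X$ on $B$ satisfy
\begin{align}
 \Ric_g+\tfrac12\mathcal L_Xg&=\lambda g+dv\otimes dv,\label{eq:base}\\
 \Delta_gv_i-X(v_i)&=-2\lambda N(\varepsilon_i,v_i)\quad\text{for all }i.\label{eq:scalar}
\end{align}
Put $u_i=\varepsilon_iv_i$. Then the metric $G$ in \eqref{eq:warped} solves \eqref{eq:soliton} with $Z=X+\nabla U$.
\end{proposition}

\begin{proof}
We have
\[
 \tfrac12\mathcal L_ZG=\tfrac12\mathcal L_Xg+\Hess_gU+\sum_i\bigl(X(u_i)+\langle dU,du_i\rangle_g\bigr)e^{2u_i}h_i .
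\]
Add this to \eqref{eq:ricci}. Since $q_i\,du_i\otimes du_i=dv_i\otimes dv_i$, the $TB$-component of \eqref{eq:soliton} is \eqref{eq:base}. The $TF_i$-component is
\[
 \Delta_gu_i-X(u_i)=\lambda(e^{-2u_i}-1),
\]
which becomes \eqref{eq:scalar} on division by $\varepsilon_i$.
\end{proof}

The fibres enter \eqref{eq:base}--\eqref{eq:scalar} only through $\varepsilon=(\varepsilon_i)$. We now treat $\varepsilon$ as a real parameter.

\section{The limiting problem}\label{sec:limit}

Fix $p\ge3$. Let $(S^p,g_0)$ be the unit sphere, and let $x=(x_0,\dots,x_p)\colon S^p\to\RR^{p+1}$ be the inclusion. Set
\begin{equation}\label{eq:constants}
 B=S^p,\qquad \lambda=\frac p2,\qquad c=\sqrt{\frac{p-2}2}>0 .
\end{equation}
We have $\Delta_{g_0}x=-px$, $dx\otimes dx=g_0$ and $\lambda+c^2=p-1$. Hence
\[
 g=g_0,\qquad v=cx,\qquad X=0
\]
solves \eqref{eq:base}--\eqref{eq:scalar} at $\varepsilon=0$.

\subsection{The radial gauge}

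We look for solutions of the form
\begin{equation}\label{eq:gauge}
 v=ce^\sigma x,\qquad \sigma\colon S^p\to\RR .
\end{equation}
Such a map is an embedding. Since $x$ is a unit vector orthogonal to the image of $dx$,
\begin{equation}\label{eq:pullback}
 dv\otimes dv=c^2e^{2\sigma}(g_0+d\sigma\otimes d\sigma).
\end{equation}

Let $\tau_g$ be the tension field of the identity map $(S^p,g)\to(S^p,g_0)$:
\[
 \tau_g^k=g^{ij}\bigl(\Gamma^k_{ij}(g_0)-\Gamma^k_{ij}(g)\bigr).
\]
From $\Hess_{g_0}x=-g_0\otimes x$ we obtain $\Delta_gx=dx(\tau_g)-(\tr_gg_0)\,x$. Therefore, for any vector field $X$,
\begin{equation}\label{eq:splitting}
 \frac{\Delta_gv-X(v)}{ce^\sigma}
 =\bigl(\Delta_g\sigma+|d\sigma|_g^2-X(\sigma)-\tr_gg_0\bigr)x
 +dx\bigl(\tau_g+2\nabla^g\sigma-X\bigr).
\end{equation}

Next, write
\[
 \frac{p\,N(\varepsilon_i,v_i)}{ce^\sigma}=px_i+E_i,\qquad
 E_i=px_i\left(\int_0^1\exp(-2t\varepsilon_ice^\sigma x_i)\,dt-1\right).
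\]
Decompose the vector $E=(E_i)$ as $E=E^\perp x+dx(E^\top)$. The function $E^\perp$ and the vector field $E^\top$ depend analytically on $(\varepsilon,\sigma,x)$. They involve no derivatives of $\sigma$, and they vanish identically when $\varepsilon=0$.

By \eqref{eq:splitting}, the part of \eqref{eq:scalar} tangent to the sphere holds exactly when
\begin{equation}\label{eq:X}
 X=\tau_g+2\nabla^g\sigma+E^\top .
\end{equation}
We take \eqref{eq:X} as the definition of $X=X(\varepsilon,g,\sigma)$. The remaining equations are $\mathcal F(\varepsilon,g,\sigma)=0$, where $\mathcal F=(\mathcal F_1,\mathcal F_2)$ is given by
\begin{equation}\label{eq:F}
\begin{aligned}
 \mathcal F_1&=\Ric_g+\tfrac12\mathcal L_Xg-\tfrac p2g-c^2e^{2\sigma}(g_0+d\sigma\otimes d\sigma),\\
 \mathcal F_2&=\Delta_g\sigma+|d\sigma|_g^2-X(\sigma)-\tr_gg_0+p+E^\perp .
\end{aligned}
\end{equation}
We have shown the following.

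\begin{lemma}\label{lem:equivalence}
If $\mathcal F(\varepsilon,g,\sigma)=0$, then $g$, the map $v$ in \eqref{eq:gauge} and the vector field $X$ in \eqref{eq:X} solve \eqref{eq:base}--\eqref{eq:scalar}. Moreover, $\mathcal F(0,g_0,0)=0$.
\end{lemma}

\subsection{The linearised operator}

Fix $\alpha\in(0,1)$. Let $\mathcal X^k$ be the Banach space of pairs $(h,s)$ of class $C^{k,\alpha}$ on $S^p$, where $h$ is a symmetric two-tensor and $s$ is a function. The map $\mathcal F$ is smooth from a neighbourhood of $(0,g_0,0)$ in $\RR^{p+1}\times\mathcal X^2$ to $\mathcal X^0$. Let $L\colon\mathcal X^2\to\mathcal X^0$ be its derivative in $(g,\sigma)$ at this point. In this subsection, all traces and covariant derivatives are those of $g_0$.

\begin{lemma}\label{lem:linearisation}
We have $L=(L_1,L_2)$, where
\begin{equation}\label{eq:L}
\begin{aligned}
 L_1(h,s)&=-\tfrac12\Delta h+\tfrac p2h-(\tr h)g_0+2\Hess s-(p-2)s\,g_0,\\
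 L_2(h,s)&=\Delta s+\tr h .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta(h)$ be the vector field dual to $\diver h-\frac12d\tr h$. On the unit sphere, the standard variation formulas \cite[Theorem~1.174]{Besse} read
\[
 D\Ric(h)=-\tfrac12\Delta h+ph-(\tr h)g_0+\tfrac12\mathcal L_{\beta(h)}g_0,\qquad
 D\tau(h)=-\beta(h).
\]
The field $X$ vanishes at $(0,g_0,0)$, and its variation is $-\beta(h)+2\nabla s$. So the variation of $\frac12\mathcal L_Xg$ is $-\frac12\mathcal L_{\beta(h)}g_0+2\Hess s$, and the terms in $\beta(h)$ cancel. The last two terms of $\mathcal F_1$ contribute $-\frac p2h-2c^2s\,g_0$, and $2c^2=p-2$. This gives $L_1$.

In $\mathcal F_2$, the terms $|d\sigma|_g^2$ and $X(\sigma)$ vanish to second order, and the variation of $-\tr_gg_0$ is $\tr h$. This gives $L_2$.
\end{proof}

\begin{proposition}\label{prop:invertible}
The operator $L\colon\mathcal X^2\to\mathcal X^0$ is an isomorphism.
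\end{proposition}

\begin{proof}
By Schauder theory, the triangular operator
\[
 (h,s)\longmapsto\bigl(\tfrac12(1-\Delta)h+2\Hess s,\ (\Delta-1)s\bigr)
\]
is an isomorphism $\mathcal X^2\to\mathcal X^0$. It differs from $L$ by terms of order zero, which are compact. Hence $L$ is Fredholm of index zero, and it suffices to prove injectivity.

Suppose $L(h,s)=0$. Then $h$ and $s$ are smooth by elliptic regularity. Put $t=\tr h$. The trace of the first equation is
\[
 -\tfrac12\Delta t-\tfrac p2t+2\Delta s-p(p-2)s=0,
\]
and the second equation is $t=-\Delta s$. Eliminating $t$ gives
\[
 \Delta^2s+(p+4)\Delta s-2p(p-2)s=0 .
\]
Thus $s$ can have a nonzero component in the $\kappa$-eigenspace of $-\Delta$ only if $\kappa$ is a root of
\[
 \chi(\kappa)=\kappa^2-(p+4)\kappa-2p(p-2).
\]
Since $p\geq3$, we have
\[
 \chi(0)=-2p(p-2)<0,\qquad \chi(p)=-2p^2<0,\qquad \chi(2p+2)=2(p-2)>0 .
\]
So one root is negative and the other lies in $(p,2p+2)$. The eigenvalues of $-\Delta$ are $\ell(\ell+p-1)$ for $\ell\geq0$, and the first three are $0$, $p$ and $2p+2$. Neither root is an eigenvalue, so $s=0$ and $t=0$.

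The first equation is now $-\Delta h+ph=0$. Pairing with $h$ and integrating gives $h=0$.
\end{proof}

\section{The perturbation problem}\label{sec:perturbation}

\subsection{Existence and regularity}

\begin{proposition}\label{prop:existence}
For all sufficiently small $\varepsilon\in\RR^{p+1}$, the system \eqref{eq:base}--\eqref{eq:scalar} on $S^p$ with $\lambda=p/2$ has a real analytic solution $(g,v,X)$ in which $v$ is an embedding. As $\varepsilon\to0$,
\begin{equation}\label{eq:convergence}
 g\to g_0\ \text{ and }\ v\to cx\ \text{ in }C^{2,\alpha},\qquad X\to0\ \text{ in }C^{1,\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:invertible} and the implicit function theorem, there is a smooth map $\varepsilon\mapsto(g,\sigma)\in\mathcal X^2$, defined near $0$ and equal to $(g_0,0)$ at $0$, with $\mathcal F(\varepsilon,g,\sigma)=0$. Lemma~\ref{lem:equivalence} gives the solution, and \eqref{eq:convergence} follows from \eqref{eq:gauge} and \eqref{eq:X}.

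It remains to prove regularity. The term $\frac12\mathcal L_{\tau_g}g$ cancels all second derivatives in $\Ric_g$ except for $-\frac12g^{ij}\partial_i\partial_jg$, as in \cite{DeTurck}. In analytic coordinates, $\mathcal F=0$ therefore has the form
\[
 g^{ij}\partial_i\partial_j\sigma=\Psi,\qquad
 -\tfrac12g^{ij}\partial_i\partial_jg_{kl}+2\partial_k\partial_l\sigma=\Psi_{kl},
\]
where $\Psi$ and $\Psi_{kl}$ are analytic functions of the coordinates, of $(g,\sigma)$, and of their first derivatives.

If $(g,\sigma)$ is of class $C^{k,\alpha}$ with $k\geq2$, Schauder estimates for the first equation give $\sigma\in C^{k+1,\alpha}$. The second equation then gives $g\in C^{k+1,\alpha}$. Hence the solution is smooth. The principal symbol is triangular with invertible diagonal blocks, so the system is elliptic. Smooth solutions of analytic elliptic systems are analytic \cite{Morrey}.
\end{proof}

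From now on, let $(F_i,h_i)$ be as in the Main Theorem and put $\varepsilon_i=q_i^{-1/2}$. We assume that $\min_iq_i$ is large enough for Proposition~\ref{prop:existence} to apply. Below we increase this lower bound twice, each time by an amount depending only on $p$. By Proposition~\ref{prop:reduction}, we obtain a shrinking Ricci soliton $G$ on $M$, with vector field $Z=X+\nabla U$.

\subsection{The potential}

\begin{proposition}\label{prop:potential}
The potential $f$ of $G$ is a function on $S^p$, and
\begin{equation}\label{eq:potential}
 \nabla f=X+\sum_i\sqrt{q_i}\,\nabla v_i .
\end{equation}
In particular, up to a constant it depends only on $(q_0,\dots,q_p)$.
\end{proposition}

\begin{proof}
By Perelman's theorem, $Z=\nabla f+K$, where $f$ is a function on $M$ and $K$ is a Killing field of $G$. Taking divergences gives
\[
 \Delta_Gf=\diver_GZ=e^{-U}\diver_g(e^UZ).
\]
The equation $\diver_g(e^U\nabla\psi)=\diver_g(e^UZ)$ has a solution $\psi$ on $S^p$, and its lift satisfies $\Delta_G\psi=\Delta_Gf$. Since $M$ is closed and connected, $f-\psi$ is constant. So $f$ is a function on $S^p$, and $K$ is a vector field on $S^p$.

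The $TF_i$-component of $\mathcal L_KG=0$ says that $K(u_i)=0$. Thus $dv(K)=0$, and $K=0$ because $v$ is an embedding. Hence $\nabla f=Z$, which is \eqref{eq:potential}.
\end{proof}

\section{The geometry of the solitons}\label{sec:geometry-solitons}

\subsection{Critical points and curvature}

\begin{lemma}\label{lem:minimum}
If $\min_iq_i$ is sufficiently large, then $f$ has exactly two critical points on $S^p$. In particular, $f$ is nonconstant and attains its minimum at a single point $b\in S^p$.
\end{lemma}

\begin{proof}
Let $Q=\sum_iq_i$, and let $a\in\RR^{p+1}$ be the unit vector with $a_i=\sqrt{q_i/Q}$. By \eqref{eq:potential},
\[
 Q^{-1/2}\nabla f=\nabla^g\langle a,v\rangle+Q^{-1/2}X .
\]
By \eqref{eq:convergence}, the $C^1$-distance from this vector field to $c\,\nabla^{g_0}\langle a,x\rangle$ tends to zero as $\varepsilon\to0$, uniformly in $a$. The latter field has exactly two zeros, both nondegenerate. The same therefore holds for every vector field within some $C^1$-distance $\delta>0$ of it, and $\delta$ is independent of $a$ by rotational symmetry. The two critical points of $f$ must be its minimum and its maximum.
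\end{proof}

\begin{lemma}\label{lem:dense}
If $\min_iq_i$ is sufficiently large, then $A_0,\dots,A_p$ are all invertible on a dense open subset $\Omega\subset S^p$.
\end{lemma}

\begin{proof}
By \eqref{eq:convergence},
\[
 \varepsilon_i^{-1}A_i=\Hess_gv_i+\varepsilon_i\,dv_i\otimes dv_i\longrightarrow-cx_ig_0
\]
uniformly as $\varepsilon\to0$. So, for small $\varepsilon$, every $A_i$ is invertible at the point $(1,\dots,1)/\sqrt{p+1}$. The function $\prod_i\det A_i$ is analytic by Proposition~\ref{prop:existence}, and it is not identically zero. It is therefore nonzero on a dense open set.
\end{proof}

\begin{lemma}\label{lem:holonomy}
At every point $m\in M$ lying over $\Omega$, the curvature endomorphisms of $G$ generate the Lie algebra $\mathfrak{so}(T_mM)$.
\end{lemma}

\begin{proof}
Write $T_mM=\mathcal H\oplus\mathcal V$, where $\mathcal H$ is tangent to $S^p$ and $\mathcal V=\bigoplus_iTF_i$. Let $Y\wedge V$ denote the skew endomorphism $T\mapsto G(Y,T)V-G(V,T)Y$. By \eqref{eq:mixed},
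\[
 R(Y,V)=(A_iY)\wedge V\qquad\text{for }Y\in\mathcal H,\ V\in TF_i .
\]
Each $A_i$ is invertible, so the span of the curvature endomorphisms contains $\mathcal H\wedge\mathcal V$. For unit vectors $Y\in\mathcal H$ and $V\in\mathcal V$, and arbitrary $Y'\in\mathcal H$ and $V'\in\mathcal V$, we have
\[
 [Y\wedge V,\,Y'\wedge V]=Y\wedge Y',\qquad [Y\wedge V,\,Y\wedge V']=V\wedge V' .
\]
Hence the generated algebra also contains $\Lambda^2\mathcal H$ and $\Lambda^2\mathcal V$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Choose $q_*(p)\geq2$ so that Proposition~\ref{prop:existence} and Lemmas~\ref{lem:minimum} and~\ref{lem:dense} apply whenever all $q_i\ge q_*(p)$. Propositions~\ref{prop:reduction}, \ref{prop:existence} and~\ref{prop:potential} give a gradient shrinking soliton of the stated form, whose data on $S^p$ depend only on the dimensions.

If $G$ were Einstein, then $\Delta_Gf$ would be constant by \eqref{eq:gradient}. Then $f$ would be constant, contradicting Lemma~\ref{lem:minimum}.

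Let $J$ be a parallel endomorphism field on a nonempty open subset of $M$. This subset contains a point $m$ over $\Omega$. At $m$, the endomorphism $J$ commutes with all curvature endomorphisms, and hence with $\mathfrak{so}(T_mM)$ by Lemma~\ref{lem:holonomy}. Since $\dim M\geq3$, it is a multiple of the identity at $m$. So $J$ is neither a complex structure nor the projection onto a factor of a nontrivial product. Thus $G$ is essential.
\end{proof}

\subsection{Recovering the Einstein metric}

We use the theorem of Eschenburg and Heintze \cite{EH}: a complete connected Riemannian manifold, not necessarily simply-connected, has a unique decomposition as a product of a Euclidean factor and indecomposable factors. Consequently, if $N_1\times N$ and $N_2\times N$ are isometric closed manifolds, then $N_1$ and $N_2$ are isometric.

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
Normalise each positive Einstein metric $h$ on $F$ by $\Ric_h=\frac32h$. Let $h_S$ be the round metric on $S^q$ with the same Einstein constant. Apply the Main Theorem with $p=3$ and
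\[
 (F_0,h_0)=(F\times S^q,\ h+h_S),\qquad (F_i,h_i)=(S^q,h_S)\quad(i=1,2,3).
\]
This gives an essential soliton
\begin{equation}\label{eq:Gh}
 G_h=g+e^{2u_0}(h+h_S)+\sum_{i=1}^3e^{2u_i}h_S
\end{equation}
on $P\times F$, where $g$, $u_i$ and $f$ depend only on $\dim F$. Isometric metrics $h$ give isometric solitons. The formula is affine in $h$, so it preserves smooth families.

Suppose that $G_h$ and $G_{h'}$ are homothetic. By the trace of \eqref{eq:gradient}, both have average scalar curvature $\frac32\dim(P\times F)$, so they are isometric. An isometry identifies the potentials up to a constant, and hence identifies their sets of minima.

By Lemma~\ref{lem:minimum}, the set of minima for $G_h$, with its induced metric, is the product
\[
 \bigl(F,e^{2u_0(b)}h\bigr)\times\prod_{i=0}^3\bigl(S^q,e^{2u_i(b)}h_S\bigr).
\]
The same holds for $h'$, with the same constants $u_i(b)$. Cancelling the spheres shows that $h$ and $h'$ are isometric.
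\end{proof}

\subsection{Geometric consequences}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
(i) Every smooth cubic surface $\Sigma$ admits a positive K\"ahler--Einstein metric \cite{Tian}. Since $\Sigma$ has no holomorphic vector fields, the normalised metric is unique \cite{BM}, and it varies smoothly with the surface by the implicit function theorem. These metrics are irreducible and not Ricci-flat. An isometry between two of them is therefore holomorphic or antiholomorphic.

The moduli space of smooth cubic surfaces has complex dimension four. Choose $k\geq d/8$ small balls in its manifold locus such that the balls and their complex conjugates are pairwise disjoint. Taking one surface from each ball gives a smooth $8k$-parameter family of Einstein metrics on $\Sigma^k$. They are pairwise non-isometric by \cite{EH}. Now apply Corollary~\ref{cor:transfer} to the simply-connected manifolds $F=\Sigma^k\times S^m$, for all $m\ge2$.

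Boyer, Galicki and Koll\'ar \cite[Theorem~1]{BGK} constructed positive-dimensional moduli of Sasaki--Einstein metrics on $S^5$. Taking $F=S^5$ gives the second assertion.

(ii) A compact shrinking soliton has finite fundamental group \cite{Lott,Wylie}. Conversely, a finite group $\Gamma$ embeds in $\SU(m)$ for some $m\geq2$. The bi-invariant metric descends to a positive Einstein metric on $F=\SU(m)/\Gamma$, and $\pi_1(P\times F)=\Gamma$.

(iii) Apply the Main Theorem with $p\ge\max\{3,k+1\}$ and round fibres $S^{q_i}$, where $q_i\ge\max\{q_*(p),k+1\}$. The resulting products of spheres are $k$-connected, and they occur in every sufficiently large dimension.

(iv) B\"ohm \cite{Bohm} constructed a sequence of positive Einstein metrics $h_j$ on $S^5$ that converges to the sine suspension of $S^2\times S^2$. The convergence holds in the Gromov--Hausdorff sense, and smoothly away from the two singular points. Normalise by $\Ric_{h_j}=\frac32h_j$. The diameters and volumes are then bounded above and away from zero. The sectional curvatures are unbounded, since otherwise Cheeger--Gromov compactness would make the limit a manifold.

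In \eqref{eq:Gh}, the data on $S^3$ are independent of $j$. So the diameters of $G_{h_j}$ are bounded, and their sectional curvatures are unbounded by \eqref{eq:fibre-curvature}.

Finally, let $n=\dim(P\times S^5)$, and normalise the potential by $\operatorname{scal}_G+|\nabla f|^2=2\lambda f$. Perelman's entropy of the soliton is then
\[
 \log\left(\Bigl(\frac{\lambda}{2\pi}\Bigr)^{n/2}\int e^{-f}\,dV_G\right)
\]
(see \cite{CN}). By \eqref{eq:ricci}, the scalar curvature is a function on $S^3$ that does not depend on $j$, so the normalised potential does not depend on $j$ either. The entropy of $G_{h_j}$ therefore equals $\log\Vol(h_j)$ plus a constant, and it is bounded.
\end{proof}

\end{document}
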